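\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}\newcommand{\Ga}{\Gamma}\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}\newcommand{\n}{\nabla}\newcommand{\p}{\partial}
\newcommand{\A}{\mathbf A}\renewcommand{\H}{\mathbf H}
\newcommand{\Res}{\mathcal R}\newcommand{\lp}{\preccurlyeq}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Finite Time Blow-up of Skew Mean Curvature Flow from Small Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the skew mean curvature flow (SMCF) can develop a finite time singularity from arbitrarily small smooth perturbations of a flat submanifold. The initial submanifolds are graphs over $\T^{n-1}\times\R$, $n\ge3$, which are small in any prescribed Sobolev norm. The solutions remain graphs of small slope, bounded in $C^{1,\al}$ for all $\al<1$, while their mean curvature blows up at almost the self-similar rate. The singularity is produced by an infinite sequence of four-wave resonances.
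\end{abstract}
\maketitle

\section{Introduction}

Consider a family $F(t)$ of oriented $n$ dimensional submanifolds of codimension two, with second fundamental form $\A$ and mean curvature vector $\H$. Let $J$ be the positive quarter turn of the normal planes. The family is a \emph{skew mean curvature flow} (SMCF) if
\begin{equation}\label{e:SMCF}
(\p_tF)^\perp=J\H .
\end{equation}
For $n=1$ this is the vortex filament equation, whose smooth closed solutions are global. For $n\ge2$ it is a quasilinear Hamiltonian Schr\"odinger system, which models vortex membranes in ideal fluids and superfluids \cite{Kh,Je}.

Song and Sun \cite{SS} proved short time existence for compact surfaces in $\R^4$, and the local theory was extended in \cite{So,HT}. Two kinds of results describe what happens later. Far from flat submanifolds, Khesin and Yang \cite{KY} found products of round spheres of different dimensions which collapse in finite time. Near a flat $\R^n$, small decaying perturbations give global solutions. This was shown by Li \cite{Li} and by Huang, Li and Tataru \cite{HLT}, and at critical regularity for all $n\ge3$ by Shao, Zhang and Zhou \cite{SZZ1}.

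If some directions are compact, dispersion is weaker and resonances can carry energy to small scales. For the cubic Schr\"odinger equation such transfer was constructed on $\T^2$ in \cite{CKSTT}. Solutions whose Sobolev norms are unbounded in infinite time were obtained on $\T^2\times\R$ in \cite{HPTV} and on $\T^2$ in \cite{Ch}. For quasilinear equations whose cubic part is semilinear, growth by an arbitrarily large finite factor was proved in \cite{CGIS}. The cubic part of the SMCF contains four derivatives, so its resonances become faster as the frequency grows. We show that a complete cascade can then take place in finite time.

Let $\T=\R/2\pi\Z$ and $H^\infty=\bigcap_kH^k$. The graph of a function $u:\T^{n-1}\times\R\to\C$ has codimension two in the flat space $\T^{n-1}\times\R\times\C$.

\begin{theorem}\label{t:main}
Let $n\ge3$, $m\in\mathbb N$ and $\delta>0$. There is $u_0\in H^\infty(\T^{n-1}\times\R)$ with $\|u_0\|_{H^m}<\delta$ such that the SMCF starting from the graph of $u_0$ becomes singular at a finite time $T$. On $[0,T)$ the flow consists of the graphs of functions $u(t)\in H^\infty$, and
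\begin{enumerate}
\item $\sup|\H|$ and $\sup|\A|$ are both of size $(T-t)^{-1/2+o(1)}$ as $t\to T$;
\item $\|u(t)\|_{C^1}<\delta$ for all $t$, and $u(t)$ is bounded in $C^{1,\al}$ for every $\al<1$;
\item all derivatives of $u$ stay bounded outside any neighborhood of $\T^{n-1}\times\{0\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
On the universal cover we obtain entire graphs in $\R^{n+2}$ which start as close to a plane as we like, in the uniform $C^\infty$ topology, and blow up. By (2), no neck forms and the tangent planes stay H\"older continuous. Hence, in contrast with the mean curvature flow, $C^{1,\al}$ closeness to a plane gives no curvature bound.
\end{remark}

\begin{remark}
The proof needs two periodic directions and one unbounded direction. It does not cover $n=2$ or compact submanifolds. The data are spread over a long interval of $\R$, and no smallness in weighted norms is claimed.
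\end{remark}

We now describe the construction. Write the points of $\T^2\times\R$ as $(y,z)$. The solution is made of \emph{pulses} $a(t,z)e^{i(k\cdot y-|k|^2t)}$ with thin supports in $z$. If $k_1,k_3,k_2,k_4$ are consecutive vertices of a rectangle, then two overlapping pulses with frequencies $k_1,k_2$ amplify a tiny pulse with frequency $k_3$ exponentially. We use a family of rectangles with Fibonacci coordinates, along which the curvature can be made to increase indefinitely.

There are three difficulties. First, each resonance must be switched on and off, and the used pulses must be taken out of the way. This is done by \emph{control waves} of much lower frequency, which arrive from $z=+\infty$. They act on the pulses as strong potentials, although their sum is smooth and small. Second, exponential amplification magnifies errors, and it is repeated infinitely often. We design it so that the output is almost independent of the strength of the amplifying pulses. Third, the resulting configuration is very unstable. We therefore construct approximate solutions whose errors are much smaller than $\exp(-C\int\sup|\A|^2dt)$, and solve the flow backward from the singular time.

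Several ideas come from earlier work. Chains of resonant rectangles go back to \cite{CKSTT}. Singularities in which each scale produces or amplifies the next were constructed for other equations in \cite{Ta,CM,DZ}, and the backward compactness argument is that of \cite{Me}. The closest work on the SMCF is \cite{SZZ2}, which proves non-uniqueness for rough surfaces. It already uses low frequency rotating graphs as potentials, four-wave resonances, and an $L^2$ comparison with approximate solutions at the cost $\exp(C\int\sup|\A|^2dt)$.

Section~\ref{s:pre} contains the graph equation and a stability estimate. Section~\ref{s:cascade} treats the finite dimensional part of the construction. The approximate solution is built in Section~\ref{s:app}, and Theorem~\ref{t:main} is proved in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:pre}

It suffices to treat $n=3$, since a solution can be taken independent of additional periodic variables.

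\subsection{The SMCF of graphs}

The volume form of the graph of $u$ is $d\mu=\mathsf f(\n u)dx$, where
\[
\mathsf f(\xi)=\Big((1+\tfrac12|\xi|^2)^2-\tfrac14|\xi\cdot\xi|^2\Big)^{1/2},\qquad
\mathsf f':=2\frac{\p\mathsf f}{\p\bar\xi}=\xi-\tfrac12(\xi\cdot\xi)\bar\xi+O(|\xi|^5),
\]
and the dot product is complex bilinear. Put $\Pi v=(0,v)^\perp$ for $v\in\C$. Contracting the ambient volume form gives
\begin{equation}\label{e:symp}
\langle J\Pi v,\Pi v'\rangle\,d\mu=\operatorname{Re}(iv\overline{v'})\,dx .
\end{equation}
By the first variation of volume, \eqref{e:SMCF} is therefore equivalent to
\begin{equation}\label{e:graph}
\Res(u):=i\p_tu+\dv\mathsf f'(\n u)=0 .
\end{equation}
This equation is invariant under $u\mapsto\Lambda u(t/\Lambda^2,x/\Lambda)$. An ordered triple of plane waves $a_le^{ik_l\cdot y}$, $l=1,2,4$, contributes to the cubic part of $\Res$ the term
\begin{equation}\label{e:cubic}
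\tfrac12(k_1\cdot k_2)(k_3\cdot k_4)\,a_1a_2\bar a_4e^{ik_3\cdot y},\qquad k_3=k_1+k_2-k_4 .
\end{equation}

\subsection{Stability of approximate solutions}

\begin{lemma}\label{l:stab}
There is $c_0>0$ such that the following holds on $(\R/L\Z)^2\times\R$, uniformly in $L\ge1$.
\begin{enumerate}
\item Data in $H^\infty$ with $\|\n u\|_\infty\le c_0$ have a unique local $H^\infty$ solution of \eqref{e:graph}, in both time directions. It continues as long as $\|\n u\|_\infty\le c_0$ and $\|\n u\|_{C^2}$ stays bounded.
\item Let $\tilde u\in C^1(I;H^\infty)$ and $R=\Res(\tilde u)$. Suppose that $\|\n\tilde u\|_\infty\le c_0/2$, $\|\n^2\tilde u\|_{C^l}\le B_la$ and $\|R\|_{C^l}\le B_la^2$ for all $l$, where $a$ is small in terms of the sequence $(B_l)$. If $u$ is an $H^\infty$ solution with $\|u-\tilde u\|_{C^3}\le a^2$ on $I$, then for odd $k\ge5$ and $t,t'\in I$,
\[
\|(u-\tilde u)(t)\|_{H^k}\le C_ke^{C_ka^2|I|}\Big(\|(u-\tilde u)(t')\|_{H^k}+\int_I\|R\|_{H^k}\Big).
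\]
Here $C_k$ depends only on $k$ and $(B_l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (2). Parametrize the graph of $\tilde u$ so that it moves with velocity $J\H+Y$, where $Y=(0,-iR)$ is viewed as an ambient vector field. Let $\n_t$ be the normal connection in the time direction, and recall that $J$ is parallel. The normal part of the linearization of $\p_tF=J\H+Y$ is
\[
\n_t\eta=J(\Delta\eta+\langle\eta,\A_{ab}\rangle\A^{ab})+(D_\eta Y)^\perp ;
\]
the tangential part of the variation drops out. Let $\mathcal W(\eta)$ be the integral of the remainder in the second order Taylor expansion of $\mathsf f(\n\tilde u+\n\Pi^{-1}\eta)$ about $\n\tilde u$, and let $\mathcal W'$ be its gradient in $L^2(d\mu)$. By \eqref{e:symp}, the section $\eta=\Pi(u-\tilde u)$ satisfies
\[
\n_t\eta=-J\mathcal T(\eta)+G,\qquad\mathcal T(\eta)=-\Delta\eta+\mathcal W'(\eta),
\]
with $\|G\|_{C^1}\le Ca^2$ and $\|G\|_{H^k}\le C_k(a^2\|\eta\|_{H^k}+\|R\|_{H^k})$.

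The operator $\mathcal P=\mathcal T'(\eta)$ is symmetric and uniformly elliptic. For $k=2l+3$ set
\[
\eta_l=(J\mathcal P)^lJ\mathcal T(\eta),\qquad E=\langle\mathcal P\eta_l,\eta_l\rangle_{L^2}+C_k\|\eta\|_{L^2}^2 .
\]
By ellipticity and interpolation, $E$ is comparable to $\|\eta\|_{H^k}^2$. The time derivative of the metric and the coefficients of $[\n_t,\n]$ are $O(a^2)$ with all their derivatives. Hence the coefficients of $[\n_t,\mathcal P]$ are $O(a^2)$, and they involve at most three derivatives of $\eta$. Differentiating $\eta_l$ and using the Gagliardo--Nirenberg product estimates, we get
\[
\n_t\eta_l=-J\mathcal P\eta_l+G_l,\qquad\|G_l\|_{H^1}\le C_k(a^2\|\eta\|_{H^k}+\|R\|_{H^k}).
\]
Since $\langle\mathcal P\eta_l,J\mathcal P\eta_l\rangle=0$ and $\langle\eta,J\Delta\eta\rangle_{L^2}=0$, it follows that $|E'|\le C_k(a^2E+\|R\|_{H^k}E^{1/2})$. This proves (2).

For (1), solve the parabolic system $\p_tu=(i+\kappa)\dv\mathsf f'(\n u)$, $\kappa>0$. Repeat the computation with $\tilde u=0$ and $J+\kappa$ in place of $J$. It gives $E'\le C_kE-2\kappa\|\mathcal P\eta_l\|^2_{L^2}$, where $C_k$ depends only on $\|\n u\|_{C^2}$. Letting $\kappa\to0$ yields existence and continuation, and $\bar u(-t)$ reverses time. The difference $v$ of two solutions satisfies $\p_tv=i\dv(\mathcal M\n v)$ with $\mathcal M$ smooth, symmetric and positive. Uniqueness follows from Gronwall's inequality for $\int\langle\mathcal M\n v,\n v\rangle$.
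\end{proof}

\subsection{Parameters}

Let $\phi=(1+\sqrt5)/2$. The construction has stages $j\ge j_0$, where $j_0$ is a large multiple of $16$. Put
\[
\la_j=\phi^{\lfloor j/16\rfloor},\quad\ep_j=e^{-j^{0.9}},\quad P_j=e^{j^{0.85}},\quad N_j=\lceil e^{j^{2/3}}\rceil,\quad\Ga_j=e^{\sqrt j}.
\]
Each of $\la,\ep^{-1},P,N,\Ga,j$ dominates every fixed power of the next one. We drop the index $j$ when it is fixed. Set
\[
\ell=\ep^{100},\qquad d=P\ell,\qquad\ga=\ep^{-201},\qquad V=\tfrac12\ep^{-105},\qquad\tau=j\Ga/\ga .
\]
At stage $j$ these will be the width of the pulses, their spacing, the squared curvature, half the speed of the control waves, and the remaining time.

Let $M=\la_{j_0}^{2m+2}$. We work on $(\R/2\pi M^{-1}\Z)^2\times\R$ for $-\tau_{j_0}\le t<0$, and rescale by $M$ at the end. Constants $C,c$ may depend on $m$, but not on $j$ or $j_0$. We write $X\lp Y$ if $|X|\le P^CY$.

\section{The Resonant Cascade}\label{s:cascade}

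\subsection{The frequencies}\label{s:freq}

Each stage contains one \emph{reaction}. In it two \emph{pumps}, with frequencies $k_1,k_2$, feed a \emph{signal} $k_3$ and an \emph{idler} $k_4$. Reactions $16r,\dots,16r+15$ form cycle $r$. Let $(a,b)=(F_{r+1},F_r)$ be Fibonacci numbers. The reactions of the cycle are the images of the following under the symmetries of the square, taken in the order I, II, III.
\[
\begin{array}{c|cc|c|c|c}
\text{type}&k_1&k_2&k_3&k_4&\text{number}\\\hline
\text{I}&(a,0)&(b,b)&(a,b)&(b,0)&8\\
\text{II}&(a,b)&(b,a)&(a,a)&(b,b)&4\\
\text{III}&(a,b)&(a,-b)&(a+b,0)&(a-b,0)&4
\end{array}
\]
Each row is a rectangle with diagonals $k_1k_2$ and $k_3k_4$, and $k_1\cdot k_2=k_3\cdot k_4\ge c\la^2$. Call reactions $8l,\dots,8l+7$ a \emph{layer}. Every signal of a layer is a pump in exactly two reactions of the next layer.

The signal and the idler of reaction $i$ are the \emph{pulses of index $i$}. The first eight pumps are counted as the signals of index $j_0-8,\dots,j_0-1$. Pulse $\al$ has the frequency $Mk_\al$ in $y$. We write $\hat k=k/\la$. We also let $k^*$ be the vector obtained from $k$ by replacing each $F_l$ by $\phi^l/\sqrt5$, so that $|k-k^*|\le1$. Distinct frequencies satisfy $|k-k'|\ge c|k|$.

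The \emph{intensity} of a pulse is its squared amplitude. Let $\mathcal I_r=\ga_{16r}(M\phi^r)^{-4}$ and $\theta_r=(\mathcal I_{r+1}/\mathcal I_r)^{1/2}$. Cycle $r$ starts with pumps of intensity $\mathcal I_r$. Its signals of type I are to reach the intensity $\theta_r\mathcal I_r$, and the others $\theta_r^2\mathcal I_r=\mathcal I_{r+1}$. In a reaction each pump loses the intensity that the signal gains. The scheme is feasible because
\begin{equation}\label{e:budget}
\theta_r\to\phi^{-2}<\tfrac12 .
\end{equation}
Let $I_1,I_2$ be the resulting pump intensities before reaction $j$, and $I_*$ the target intensity, in the unit $\ga(M\la)^{-4}$. By \eqref{e:budget}, the numbers $I_*$, $I_1-I_*$ and $I_2-I_*$ lie in $[c,C]$. For types II and III we have $I_1=I_2$. For type I, the ratio $I_1/I_2$ is within $o(1)$ of $1$, $\phi$ or $\phi^{-1}$.

\subsection{The amplifier}

By \eqref{e:cubic}, four resonant waves under real potentials $\Delta_\al(s)$ obey
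\begin{equation}\label{e:ode}
i\dot v_\al+\Delta_\al v_\al+\chi\,\frac{\p}{\p\bar v_\al}\big(\mathcal D+2g\operatorname{Re}(v_1v_2\bar v_3\bar v_4)\big)=0
\end{equation}
with $\chi=1$, where $g=(\hat k_1\cdot\hat k_2)^2$ and
\[
\mathcal D=\tfrac12\sum_{\al,\be}(\hat k_\al\cdot\hat k_\be)^2|v_\al|^2|v_\be|^2-\tfrac14\sum_\al|\hat k_\al|^4|v_\al|^4 .
\]
Later $\chi(s)$ will be a cutoff. Up to phase factors, only $\Delta=\Delta_3+\Delta_4-\Delta_1-\Delta_2$ matters. We also need the indefinite quadratic form
\[
B(e)=(\hat k_3\cdot e)^2+(\hat k_4\cdot e)^2-(\hat k_1\cdot e)^2-(\hat k_2\cdot e)^2
=2\big((\hat k_1-\hat k_4)\cdot e\big)\big((\hat k_2-\hat k_4)\cdot e\big).
\]

\begin{lemma}\label{l:amp}
For each reaction there are $S\le C\Ga$, a function $\Delta^0:[0,S]\to[-C,C]$ with at most four monotone pieces, and a nondecreasing weight $w$ with $w(0)\asymp e^{-\Ga}$ and $w(S)=1$, with the following property. Suppose that $\|\Delta-\Delta^0\|_{L^1}+\|\chi-1\|_{L^1}\le\ep^{1/2}$ and that $I_1,I_2$ are changed by at most $\ep^{1/2}$. Then there is $I_3\asymp e^{-2\Ga}$ such that the solutions of \eqref{e:ode} with
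\[
|v_1|^2=I_1,\quad|v_2|^2=I_2,\quad|v_3|^2\le I_3,\quad v_4=0\qquad\text{at }s=0
\]
satisfy:
\begin{enumerate}
\item They are bounded in the variables $(v_1,v_2,v_3/w,v_4/w)$. In these variables and their conjugates, the flow from any $s'$ to any $s\ge s'$ is holomorphic and bounded on a complex $\Ga^{-C}$-neighborhood of them.
\item If $|v_3(0)|^2=I_3$, then $|v_3(S)|^2=I_*$ and $\big|\p\log|v_3(S)|^2/\p\log I_l\big|\le\frac1{100}$ for $l=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $\chi=1$ and $|v_3(0)|^2=I_3=e^{-2\Ga}$. The four intensities are $I_1-I$, $I_2-I$, $I_3+I$ and $I$. With $\psi=\arg(v_1v_2\bar v_3\bar v_4)$ we have
\[
\dot I=-G\sin\psi,\qquad\dot\psi=-\Delta-\p_I\mathcal D-\p_IG\cos\psi,\qquad G=2g\sqrt{(I_1-I)(I_2-I)(I_3+I)I},
\]
and $\psi(0+)=-\pi/2$. The function $\p_I\mathcal D$ is linear:
\[
\p_I\mathcal D=\mu_1I_1+\mu_2I_2+O(I+I_3),\qquad\mu_l=B(\hat k_l)+\tfrac12|\hat k_l|^4 .
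\]
Let $\mu=(\mu_1,\mu_2)$ and $\si=g\sqrt{I_1I_2}$, and let $\n$ be the gradient in $(I_1,I_2)$.

\emph{Choice of $\Delta^0$.} On a \emph{growth interval} we take $\Delta^0=-\p_I\mathcal D$ along the solution, so that $\psi=-\pi/2$ and $\dot I=G$. Grow until $I=e^{-\Ga}$. Next take $\Delta^0=-\mu_1I_1-\mu_2I_2+\Delta_0$, with a large constant $\Delta_0$. The motion is then periodic, and we wait for $n_+$ periods. Do the same with $-\Delta_0$ for $n_-$ periods. Finally, grow until $I+I_3=I_*$. The total length of the growth intervals is $\Ga/\si+O(1)$.

Now keep $\Delta^0$ fixed and vary $I_1,I_2$. On the growth intervals $\cos\psi=0$, so $\frac d{ds}(\n I/G)=\n G/G$, where $\n G$ is taken at fixed $I$. These intervals contribute to $\n I(S)/G$ the vector
\[
Y=\int\Big(\frac1{2(I_1-I)},\frac1{2(I_2-I)}\Big)ds=\Ga\si^{-2}\n\si+O(1),
\]
which does not depend on $n_\pm$. On the waiting intervals, the system for $(\log I,\psi)$ is $O(e^{-\Ga})$-close in $C^2$ to
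\[
(\log I)^{\textstyle\cdot}=-2\si\sin\psi,\qquad\dot\psi=-\omega-2\si\cos\psi,\qquad\omega=\Delta^0+\mu_1I_1+\mu_2I_2 .
\]
All orbits of this system have the period $2\pi(\omega^2-4\si^2)^{-1/2}$. After $n_\pm$ periods $T_\pm$, a variation has changed by $-n_\pm\n T_\pm$ times the vector field. Hence, for $n_\pm=O(\Ga)$,
\begin{equation}\label{e:sens}
\frac{\n I(S)}G=Y-\frac{2\pi}{(\Delta_0^2-4\si^2)^{3/2}}\Big(4\si(n_++n_-)\n\si-\Delta_0(n_+-n_-)\mu\Big)+o(1).
\end{equation}
For types II and III, both $Y$ and $\n\si$ are parallel to $(1,1)$, and we take $n_+=n_-$. For type I, the formula for $\mu_l$ gives $\mu_2/\mu_1\to4\phi^{-3}$, which differs from $1$ and $\phi^{\pm1}$. Since $\n\si$ is parallel to $(1/I_1,1/I_2)$, the vectors $\n\si$ and $\mu$ are then uniformly independent. In all cases there are real numbers $n_\pm\asymp\Delta_0^3\Ga$ for which the main terms of \eqref{e:sens} cancel. Rounding them to integers costs $O(\Delta_0^{-2})$. For large $\Delta_0$ this gives (2) with $\frac1{200}$ in place of $\frac1{100}$.

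\emph{Proof of \textup{(1)}.} Let $w(s)=e^{-\si L(s)}$, where $L(s)$ is the growth time remaining after $s$. Then $w\le Ce^{-c(S-s)}$. Consider the linear system for $(v_3,\bar v_4)$ with undepleted pumps. The Hermitian part of its matrix has norm $\si$. On each waiting interval it is conjugate by phase factors to a constant system with bounded solutions. Its propagator is therefore at most $Cw(s)/w(s')$. The same reasoning applies to the nonlinear system, because $g|v_1v_2|\le\si$ and the coefficients change by only $O(\Ga e^{-\Ga})$ on the waiting intervals. Thus $|v_3|+|v_4|\le Cw$.

In the weighted variables the linearized system is triangular, up to coefficients of size $O(e^{-c(S-s)})$. Its pump block grows at most linearly, since it preserves the variations of $|v_1|^2$ and $|v_2|^2$. The other block is the one just estimated. By Gronwall's inequality the full propagator is $O(\Ga^2)$. The weighted system is polynomial with bounded coefficients, so Duhamel's formula gives (1).

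\emph{Perturbations.} By (1), the allowed perturbations change the solutions and their derivatives with respect to the data by $O(\Ga^C\ep^{1/2})$. The computation leading to \eqref{e:sens} also gives $\p I(S)/\p\log I_3=G/(2\si)+o(1)$. A small relative change of $I_3$ therefore restores $|v_3(S)|^2=I_*$.
\end{proof}

\subsection{The positions}

A control wave with direction $e\in\R^2$ will move pulse $\al$ to the right by an amount proportional to $(k_\al\cdot e)^2$. We therefore consider positions
\[
X_\al=c_\al+Q(k_\al^*),
\]
with constant \emph{offsets} $c_\al$ and an increasing path $Q$ of quadratic forms on $\R^2$. Put $Z_j=-\frac74\sum_{r\ge\lfloor j/16\rfloor}d_{16r}$, so that $|Z_j|\asymp j^{0.1}d_j$.

\begin{lemma}\label{l:path}
There are offsets and a polygonal path through points $Q^*_{j_0-1},Q_{j_0},Q_{j_0}^*,Q_{j_0+1},\dots$ such that the part from $Q_{j-1}^*$ to $Q_j^*$ has the following properties.
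\begin{enumerate}
\item It has four legs on each side of $Q_j$. Their increments have the form $\vartheta\,e\otimes e$ with $|e|=1$ and $0<\vartheta\le Cd\la^{-2}$.
\item A pulse of index $i\le j$ stays within $Cd_i$ of $Z_i$. A pulse of index $i\in(j,j+j^{2/3}]$ stays within $Ce^{j^{2/3}}d_j$ of $Z_j$.
\item At $Q_j$ the four pulses of reaction $j$ have the same position. On the two adjacent legs, $X_1=X_2$ and $X_3=X_4$.
\item Attach the interval $|z-X_\al|\le2\ell_i$ to each pulse of index $i\in[j/2,j+j^{2/3}]$. At $Q_{j-1}^*$ and $Q_j^*$ these intervals are disjoint. On the two legs adjacent to $Q_j$, only the four intervals of reaction $j$ can meet. On the other legs, no three have a common point. Intervals whose indices differ by more than $j^{0.8}$ never meet.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A reference path.} For each reaction there is a positive definite form $E$ with equal values at $k_1^*,k_2^*,k_3^*$. For the three rows of the table these are
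\[
\phi^{-2}\xi_1^2-\xi_1\xi_2+\phi\xi_2^2,\qquad(\xi_1+\xi_2)^2+(4\phi^4-\phi^6)(\xi_1-\xi_2)^2,\qquad\xi_1^2+(\phi^4-\phi^2)\xi_2^2 .
\]
The three vectors are pairwise non-parallel, and $k_4^*$ is a shorter multiple of one of them. So no nonzero form has equal values at all four. Consequently any four offsets determine exactly one $Q$ at which the four positions agree.

Let $\varsigma_r=5\phi^{-2r-2}d_{16r}$ and $Q^{(r+1)}=Q^{(r)}+\varsigma_r\mathrm{Id}$. Choose reference offsets so that the pumps and signals of type I in cycle $r$ are at $Z_{16r}$ when $Q=Q^{(r)}$. This fixes the offset of every signal. At $Q^{(r)}+t\varsigma_r\mathrm{Id}$, measure positions from $Z_{16r}$ in the unit $d_{16r}$. The pumps of types II and III are at $(1+\phi^{-2})t$. Their signals are at $\frac74+2(t-1)$ and $\frac74+\phi^2(t-1)$ respectively. They meet at $t_{\rm II}=0.40\ldots$ and $t_{\rm III}=0.70\ldots$ With $t_{\rm I}=0$, put
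\[
\bar Q_j=Q^{(r)}+\varsigma_r\big(t_{\rm type}\mathrm{Id}+\kappa^{16r+16-j}E\big).
\]
For a small fixed $\kappa$, all differences $\bar Q_{j+1}-\bar Q_j$ are positive definite. Choose the reference offset of each idler so that all four positions agree at $\bar Q_j$.

\emph{A random perturbation.} Choose the offsets independently and uniformly within $cd_i$ of their reference values, and let $Q_j$ be the point where the four positions agree. Independently, choose $Q_j^*$ uniformly in the ball of radius $c\varsigma_r$ about $\frac12(\bar Q_j+\bar Q_{j+1})$.

Let $e_j$ be a unit vector orthogonal to $k_1^*+k_2^*$. The center of the rectangle is not parallel to a side, so
\[
(k_1^*\cdot e_j)^2=(k_2^*\cdot e_j)^2\ne(k_3^*\cdot e_j)^2=(k_4^*\cdot e_j)^2 .
\]
The two \emph{short legs} adjacent to $Q_j$ have the increment $P^{-3/4}\varsigma_r\,e_j\otimes e_j$.

Up to scaling and errors $o(1)$, there are sixteen differences $\bar Q_{j+1}-\bar Q_j$. For each, fix unit vectors $e^1,e^2,e^3$ such that it lies in the interior of the cone spanned by the $e^l\otimes e^l$. If $c$ is small, we can join $Q_j^*$ to each neighboring short leg by three legs in these directions. We choose the $e^l$ generically, so that the following holds for each neighboring reaction. The four velocities $(k_\al^*\cdot e^l)^2$ are distinct. Also, for any three of the four pulses, any two of the $e^l$ and the direction of the short leg give velocity vectors which are independent in $\R^3/\R(1,1,1)$.

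Properties (1)--(3) now hold. The last assertion of (4) follows from (2), since $d_i/d_{i'}\ge e^{cj^{0.7}}$ when $i'-i\ge j^{0.8}/2$.

\emph{Avoiding overlaps.} Let $L$ denote factors $e^{Cj^{0.8}}$. Consider two or three pulses whose indices differ by at most $j^{0.8}$, the least being $i$. Their offsets have densities at most $L/d_i$. At $Q_{j-1}^*$, $Q_j$ or $Q_j^*$, two positions are closer than $P_i^{-1/2}d_i$ with probability at most $LP_i^{-1/2}$. The only exception is a pair from reaction $j$ at $Q_j$. Indeed, in every other case one of the two offsets is independent of the remaining quantities. On a short leg the pulses move by at most $LP^{-3/4}d$, which is much less than $P_i^{-1/2}d_i$.

On one of the other legs, take three pulses with velocities $q_\al,q_\be,q_\ga$. If these are all equal, put $\Lambda=X_\al-X_\be$. Otherwise put
\[
\Lambda=\frac{(q_\be-q_\ga)X_\al+(q_\ga-q_\al)X_\be+(q_\al-q_\be)X_\ga}{\max q-\min q}.
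\]
Then $\Lambda$ is constant on the leg, and $|\Lambda|\le C\ell_i$ if the three intervals meet. The velocities lie in finitely many geometric progressions of ratio $\phi^2$, so the nonzero coefficients of $\Lambda$ are at least $1/L$ in modulus.

If the triple is not contained in reaction $j$, then a pulse outside that reaction has a nonzero coefficient. Its offset is independent of the leg, so $|\Lambda|\le C\ell_i$ has probability at most $L/P_i$. If the triple is contained in reaction $j$, then $\Lambda$ vanishes at $Q_j$. By the choice of directions, $|\Lambda|\ge cP^{-3/4}d\gg\ell$ on a leg next to a short leg. On the remaining legs $\Lambda$ is an affine function of the random endpoint $Q^*$ with slope at least $c\la^2$, and the probability is at most $C/P$.

The total probability of failure is at most $\sum_{j\ge j_0}Cj^3LP_{j/2}^{-1/2}<1$.
\end{proof}

\section{Approximate Solutions}\label{s:app}

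\subsection{Pulses and control waves}\label{s:ansatz}

In stage $j$ we use the variables
\[
x=z/\ell,\qquad\hat t=\ga(t+\tau),\qquad s=\hat t+\ep^4x .
\]
In the coordinates $(s,x)$ we have $\p_t=\ga\p_s$ and $\p_z^2=\ga\ep D^2$, where $D=\p_x+\ep^4\p_s$. The lines $s=\text{const}$ move to the left with speed $2V$. The \emph{window} of the stage is the strip $0\le s\le S+2$. It reaches the point $z$ at the time $T_j(z)=-\tau-z/(2V)$ and takes the time $O(\tau/j)$ to pass. Since $\tau$ and $1/V$ decrease at the relative rates $(201+o(1))\,0.9j^{-0.1}$ and $(105+o(1))\,0.9j^{-0.1}$,
\begin{equation}\label{e:gap}
T_{j+1}(z)-T_j(z)\ge cj^{-0.1}(\tau+|z|/V)\qquad\text{for }z\ge-3.1V\tau .
\end{equation}
For $t<0$ the window lies in $z>-2V\tau$. Thus the windows are disjoint for $t<0$, and the gaps between them are much longer than the windows.

The \emph{pulses of stage $j$} are those of index $i\le j+j^{2/3}$ with $|Z_i|\le3V\tau$. The window does not reach older pulses before $t=0$. As $V\tau\lp\ep^{96}$, the pulses of the stage satisfy
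\begin{equation}\label{e:range}
i\ge0.95j,\qquad c\la^{0.95}\le|k_\al|\lp\la .
\end{equation}
Each is considered for $s_\al\le s\le Cj\Ga$. If it also belongs to stage $j-1$, its \emph{entrance line} $s=s_\al$ crosses its center halfway between the two windows. Otherwise $s_\al=-5$.

\emph{The controls.} All cutoffs and bump functions are of Gevrey class $2$. Starting from $s=1$, we run through the first four legs of Lemma~\ref{l:path}, rest at $Q_j$ on an interval of length $S$, and run through the other four legs. Each leg takes an interval of length $\ep$, with pauses of length $\ep$ in between. On a leg with direction $e$ we let
\[
Q'(s)=2\ep^5\ell\la^{-2}f(s)^2\,e\otimes e,
\]
where $f\lp\ep^{-3}$ is a multiple of a bump function at scale $\ep$. The velocity of pulse $\al$ in $x$ is $q_\al=\ell^{-1}Q'(k_\al^*)$.

Divide the rest interval into boundedly many parts on which $\Delta^0$ has one sign. On each part take a unit eigenvector $e$ of $B$ with that sign. Let $f$ be $(\Delta^0/B(e))^{1/2}$, cut off near the ends of the part and mollified at scale $\ep$.

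We now have boundedly many pairs $(f,e)$, with supports at mutual distance at least $\ep$. To each we attach a control wave with frequency $p\in\Z^2$, and we write $f=f_p$. The vector $p$ will be chosen in the square of side $N^7$ centered at $\ep^{-3}e$. Hence $|p/|p|-e|\le\ep^2$. Let $\si_{\al p}=(\hat k_\al\cdot p)^2/|p|^2$, and define $S_\al(s)$ by
\begin{equation}\label{e:eik}
S_\al'+\ep^9S_\al'^2=\sum_p\si_{\al p}f_p^2,\qquad S_\al'\ge0,\qquad S_\al(0)=0 .
\end{equation}
Then $S_\al'\lp\ep^{-6}$, $S_\al''\lp\ep^{-7}$ and $2\ep^5S'_\al-q_\al\lp\ep$.

\emph{Tubes.} The tube of a pulse of index $i$ is $|z-X_\al(s)|\le\ell_i$ if $i\ge j$, and $|z-X_\al(s)|\le\ell_{8\lfloor i/8\rfloor}$ if $i<j$. Controls are considered for $-\ga\le\hat t\le P$. Fix a nonincreasing function $\Omega(\hat t)$, equal to $P$ for $\hat t\ge-P$, which is a smoothed version of $|\hat t|$ for $\hat t\le-P$. The tube of a control is $\operatorname{dist}(s,\operatorname{supp}f_p)\le2\ep^2\Omega$.

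By \eqref{e:gap}, tubes of controls from different stages are disjoint for $t<0$. Within one stage, they are disjoint wherever $\Omega\le\ep^{-1}/5$, and in particular wherever pulses are present. At earlier times they may overlap each other.

\emph{The ansatz.} Put $\theta_\al=Mk_\al\cdot y-M^2|k_\al|^2t$ and $\theta_p=Mp\cdot y-M^2|p|^2t-Vz-V^2t$. We look for
\[
u=\sum_{|\nu|\le N}U_\nu(s,x)e^{i\nu\cdot\theta}.
\]
Here $\nu$ is an integer vector indexed by the pulses and controls, with entries summing to $1$. It is taken modulo the relation $\theta_1+\theta_2=\theta_3+\theta_4$ of reaction $j$, and $|\nu|$ is the least $\ell^1$ norm of a representative. We require that $U_\nu$ vanish at a point unless some representative involves only tubes containing that point. This condition is preserved by products. The \emph{main} harmonics are
\[
U_\al=\sqrt\ga\,(M|k_\al|)^{-2}e^{iS_\al}b_\al,\qquad U_p=\sqrt\ga\,(M^2\la|p|)^{-1}b_p .
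\]
For them, the condition means that each is supported in its own tube. Indeed, three pulse tubes meet only where the tubes of pulses $1,2$ coincide and those of pulses $3,4$ coincide.

We expand $\Res(u)$ in the same harmonics, and divide each main component by $\ga$ times its prefactor. By \eqref{e:cubic} and \eqref{e:eik}, the components are
\begin{gather}
i\p_sb_\al+2i\ep^5S_\al'Db_\al+\ep D^2b_\al+i\ep^9S_\al''b_\al+\sum_p\si_{\al p}(|b_p|^2-f_p^2)b_\al+\mathcal C_\al(b)+\mathcal E_\al,\label{e:pulse}\\
(i\p_{\hat t}+\ep^9\p_s^2)b_p+\mathcal E_p\qquad\text{in the coordinates }(\hat t,s),\label{e:control}\\
-M^2\mathfrak d_\nu U_\nu+\mathcal E_\nu\qquad\text{for the other harmonics}.\label{e:other}
\end{gather}
Here $\mathcal C_\al$ is the sum of the terms \eqref{e:cubic} formed from three pulses. Its coefficients are $\lp1$ by Lemma~\ref{l:path}(4). The divisor is $\mathfrak d_\nu=|\kappa_\nu|^2-\sum\nu_l|k_l|^2$, where $\kappa_\nu=\sum\nu_lk_l$, the sums run over pulses and controls, and $k_p=p$. The remaining terms $\mathcal E$ are estimated in Section~\ref{s:iter}.

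A non-main harmonic which involves only controls is called \emph{low}. Low harmonics occur only where control tubes overlap, hence for $\hat t\le-c\ep^{-1}$, long before the controls meet any pulse. We treat them separately in Lemma~\ref{l:past}. Until then we work only on $\hat t\ge-2P$, where there are none.

\emph{The model.} Let $\chi(s)$ be a cutoff at scale $\ep$. It vanishes on the two groups of legs, including the pauses, and equals $1$ outside their $\ep$-neighborhoods. The model system is
\begin{equation}\label{e:model}
i(\p_s+q_\al\p_x)b_\al+\chi\,\mathcal C_\al(b)=0 .
\end{equation}
Where $\chi=0$ it is a translation. On the rest interval, the variables $v_\al=|\hat k_\al|^{-2}e^{iS_\al}b_\al$ of reaction $j$ solve \eqref{e:ode} at each $x$, with $\Delta_\al=S_\al'$, and Lemma~\ref{l:amp} applies. In all other cases a pulse is alone and solves $i\p_sb+\frac12\chi|b|^2b=0$.

Let $\rho_i(z)$ be a bump function equal to $1$ for $|z|\le\ell_{i+1}$ and supported in $|z|\le\ell_i$. We define a model solution $b^0$ through all stages. The first eight pumps start with the profile $\rho_i(z-X_\al)$ and the intensity $\mathcal I_{j_0/16}$. Any other signal enters its first stage with the profile $\rho_i(z-X_\al)$ and the intensity $I_3$ given by Lemma~\ref{l:amp} for its own reaction. Idlers enter with amplitude zero. At an entrance line, a pulse takes over the physical amplitude which it had, as a function of $z$, on the line $s=\text{const}$ of the previous stage through the same center.

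By induction, both pumps of reaction $j$ are constant on the tube of its signal. Their intensities there are $I_l+O(e^{-\Ga})$. After the reaction, its pulses are constant on the \emph{plateau} $|z-X_\al|\le\ell_{j+1}$, where the signal has exactly its target intensity.

\subsection{Norms and divisors}

For a function $h(s,x)$ define, at each point,
\[
|h|_*=\sum_{a,b\ge0}\frac{r_x^ar_s^b}{((a+b)!)^4}|\p_x^a\p_s^bh| .
\]
Here $r_x=P^{-C_0}$. We take $r_s=\ep^6P^{-2C_0}$ in the window, and $r_s=P^{-2C_0}$ outside it. This expression is submultiplicative. If both radii are reduced by the factor $1-1/(CjN)$, then $\p_x$ costs a factor $\lp1$, and $\p_s$ costs a factor $\lp\ep^{-6}$ in the window and $\lp1$ outside. We make $O(N)$ such reductions in each stage without further mention, and lose at most the fraction $1/j$ in total.

On passing to the next stage, $\ell$ and $1/\ga$ decrease by a fraction $cj^{-0.1}$, and the direction of $\p_x$ changes by $O(\ep^4)\p_s$. So in the gap, the final norms of one stage control the initial norms of the next.

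Let $w_i=1$ for $i<j$ and $w_i=e^{-\Ga_i}$ for $i>j$. Let $w_j(s)$ be the weight of Lemma~\ref{l:amp}, extended by constants. For a pulse of index $i$ write $w_\al=w_i$. Set $w_\nu=\prod_iw_i^{|\nu_i'-\nu_i''|}$, where $\nu_i'$ and $\nu_i''$ are the entries of $\nu$ at the signal and the idler of index $i$. This is well defined on classes, and
\begin{equation}\label{e:alg}
\sum_\nu2^{|\nu|}w_\nu^{-1}|U_\nu|_*
\end{equation}
is an algebra norm. Let $\ep_*=\ep$ in the window and $\ep_*=1$ outside. With $\mathfrak s=\sqrt\ga/(M\la)$, define
\begin{align*}
[h]_\al&=\int\sup_x\frac{|h|_*}{w_\al}\,ds+\sup\frac{\ep_*|h|_*}{w_\al},\\
\|U\|&=\sum_\al\Big(\sup\frac{|b_\al|_*}{w_\al}+[\p_sb_\al]_\al\Big)+\la^{1/4}\sum_p\sup|b_p|_*
+\frac{\la^{1/4}}{\mathfrak s}\sup\sum_{\nu\text{ not main}}\frac{2^{|\nu|}}{w_\nu}M(1+|\kappa_\nu|)|U_\nu|_* .
\end{align*}

\begin{lemma}\label{l:model}
If $C_0$ is large, then $\|b^0\|\lp1$. Let $h$ solve the linearization of \eqref{e:model} at $b^0$, with right hand sides $g_\al$ supported in the tubes. Then
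\[
\|h\|\lp\sum_\al\big(|h_\al(s_\al)|_x/w_\al+[g_\al]_\al\big),
\]
where $|\cdot|_x$ is the supremum in $x$ of the part of $|\cdot|_*$ without $s$-derivatives.
\end{lemma}

\begin{proof}
Consider first the $x$-derivatives. The model flow is composed of translations, the maps of Lemma~\ref{l:amp}, and phase rotations whose angles are linear in the intensities. Consecutive rotations of a pulse combine into one rotation, with coefficients $\lp1$. The profile of a new signal depends only on $\rho_i$ and on constants. Afterwards it is affected only by the eight reactions of the next layer. Thus every profile arises from the bump functions by a bounded number of maps, each holomorphic and bounded on a neighborhood of radius $P^{-C}$. Cauchy's estimates give the bound $\lp1$, for the weighted profiles and for the linearized flow, at some radius $P^{-C}$. Duhamel's formula then bounds the $x$-derivatives of $h$.

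The $s$-derivatives follow from the equation $\p_sh=-q\p_xh+\mathcal Ah-ig$, and in the same way for $b^0$. The terms containing $h$ are absorbed, because $r_s(|q|_*/r_x+|\mathcal A|_*)$ is small in the weighted variables. Finally, $q_\al\lp\ep^{-1}$ is supported on a set of length $O(\ep)$, which gives the bound for $[\p_sh_\al]_\al$.
\end{proof}

\begin{lemma}\label{l:div}
The frequencies $p$ can be chosen so that $|\mathfrak d_\nu|\ge\la^{1/2}$ for every non-main harmonic with $|\nu|\le N$ that occurs on $\hat t\ge-2P$.
\end{lemma}

\begin{proof}
At any point there is at most one control, together with at most two pulses or the four pulses of reaction $j$. Two pulses which meet have different frequencies, since otherwise they would have the same velocity.

Suppose that $\nu_p=0$. For two pulses, $\mathfrak d_\nu=-\nu_\al\nu_\be|k_\al-k_\be|^2$. For the rectangle, write $\kappa_\nu=k_4+l(k_1-k_4)+l'(k_2-k_4)$. Then
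\[
\mathfrak d_\nu=l(l-1)|k_1-k_4|^2+l'(l'-1)|k_2-k_4|^2 .
\]
In both cases $|\mathfrak d_\nu|\ge c\la^{1.9}$ unless $\nu$ is main.

Suppose that $\nu_p\ne0$ and that $\nu$ is not main. Put $\kappa'=\sum\nu_\al k_\al$ and $\omega'=\sum\nu_\al|k_\al|^2$, with sums over the pulses. Then
\[
\mathfrak d_\nu=|\kappa'|^2-\omega'+2\nu_p\kappa'\cdot p+\nu_p(\nu_p-1)|p|^2 .
\]
If $|\kappa'|<\la^{2/3}$, then at least two pulses are involved and $\sum\nu_\al\ne0$. Let $k,k'$ be the frequencies of the two pulses, or $k_1,k_2$ in the case of the rectangle. We have
\[
\omega'=\kappa'\cdot(k+k')-\Big(\sum\nu_\al\Big)k\cdot k' .
\]
Moreover $|k\cdot k'|\ge c\la^{1.9}$; for two pulses this holds because they must be almost parallel. So $|\mathfrak d_\nu|\ge c\la^{1.9}$ for every $p$.

If $|\kappa'|\ge\la^{2/3}$, then in one coordinate direction $\mathfrak d_\nu$ is monotone in $p$, with steps at least $\la^{2/3}$. This excludes at most one point from each row of the square in that direction. There are at most $N^6$ harmonics to consider, so some $p$ is not excluded.
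\end{proof}

\subsection{The iteration}\label{s:iter}

Call a term \emph{negligible} if it is $O(e^{-cN})$ in the norm \eqref{e:alg}, with $3/2$ in place of $2$. We use the following fact about the free flow. If $h$ is supported at distance at least $\varrho$ from $s$, then each integration by parts in
\begin{equation}\label{e:kernel}
e^{i\vartheta\p_s^2}h(s)=(4\pi i\vartheta)^{-1/2}\int e^{i(s-s')^2/4\vartheta}h(s')\,ds'
\end{equation}
gains the factor $2|\vartheta|/\varrho$ and costs one derivative. Suppose that $|\vartheta|\le C\ep^9\Omega$, $\varrho\ge c\ep^2\Omega/N$, and derivatives cost $\lp\ep^{-6}$. Then each step gains a factor $\lp\ep$. After $N$ steps the value is negligible, together with its derivatives.

\begin{lemma}\label{l:iter}
Suppose that each pulse coming from stage $j-1$ has a negligible residual near its entrance line, and differs there from $b_\al^0$ by at most $\ep^{3/4}w_\al$ in $|\cdot|_*$. Then these pulses extend to a function $u$ of the above form on $\hat t\ge-2P$, with the following properties.
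\begin{enumerate}
\item The residual is negligible, except on the tubes of newly entering pulses for $s\le-4$.
\item The pulses solve \eqref{e:model} up to errors $g_\al$ with $[g_\al]_\al\lp\ep$.
\item In the norm $\|\cdot\|$, the non-main harmonics and $b_\al-b_\al^0$ are $\lp\ep^{3/4}$, and $b_p-b_p^0$ is as well. Here $b_p^0$ is $e^{i\ep^9\hat t\p_s^2}f_p$, cut off at distance $\ep^2\Omega$ from $\operatorname{supp}f_p$.
\end{enumerate}
This is understood with the nonlinear terms of the control equations \eqref{e:control} multiplied by a cutoff $\zeta(\hat t)$, which equals $0$ for $\hat t\le-P$ and $1$ for $\hat t\ge-P/2$. In particular $b_p=b_p^0$ for $\hat t\le-P$.
\end{lemma}

\begin{proof}
Let $U^0$ consist of the controls $b_p^0$, no non-main harmonics, and pulses which pass from their incoming values to $b_\al^0$ on $[s_\al+1,s_\al+2]$. We correct the residual of pulse $\al$ only after multiplying it by a cutoff which rises from $0$ to $1$ on $[s_\al,s_\al+1]$. The part left over is negligible, except for the new pulses. Note that $b_p^0-f_p\lp\ep^{9-2-3}$, and hence
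\begin{equation}\label{e:pot}
|b_p^0|^2-f_p^2\lp\ep .
\end{equation}

Let $\mathcal L$ be the linear operator given by the linearization of \eqref{e:model} at $b^0$, the free operator in \eqref{e:control}, and the multipliers $-M^2\mathfrak d_\nu$. We define an approximate inverse $\mathcal S$. For pulses we use Lemma~\ref{l:model} with zero data. For non-main harmonics we divide. For controls we use Duhamel's formula forward in $\hat t$. It commutes with derivatives and, by Sobolev's inequality, has norm at most $\ep^{-C}$. In the $l$-th step we cut off the result at distance $(1+(l+1)/(2N))\ep^2\Omega$ from $\operatorname{supp}f_p$. By \eqref{e:kernel} this causes a negligible error. Thus $\mathcal S$ respects the support conditions.

Write the components of the residual with $|\nu|\le N$ as $\mathcal L(U-U^0)+\mathcal N(U)$. We claim that, for $U,U'$ within distance $\ep^{2/3}$ of $U^0$,
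\begin{equation}\label{e:contr}
\|\mathcal S\mathcal N(U^0)\|\lp\ep^{3/4},\qquad\|\mathcal S(\mathcal N(U)-\mathcal N(U'))\|\lp\ep^{2/3}\|U-U'\| .
\end{equation}

Consider first the terms $\mathcal E$. Apart from the factors $M\kappa_\nu$ and $M^2\sum\nu_l|k_l|^2$, derivatives in $t$ and $z$ cost $\ep^{-C}=\la^{o(1)}$. By \eqref{e:range}, $\n u$ is bounded in the algebra \eqref{e:alg} by $\la^{0.06}\mathfrak s$, and it is Lipschitz in $U$ with the same constant. So $\mathsf f'(\n u)-\n u$ is bounded and Lipschitz with constant $C\la^{0.18}\mathfrak s^3$. The following bounds are also Lipschitz bounds.
\begin{itemize}
\item In \eqref{e:other} we have $1+|\kappa_\nu|\le\la^{1.01}$. By Lemma~\ref{l:div}, the contribution to the norm after division is at most $\ep^{-C}\la^{-1/2}(1+\la^{1/4+0.2})\le\la^{-0.04}$.
\item In \eqref{e:control} the outer divergence costs only $M\ep^{-C}$. So $\mathcal E_p$ is at most $\ep^{-C}\la^{0.18-2}$.
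\item In \eqref{e:pulse} the divergence and the normalization together cost $\lp\mathfrak s^{-3}$. Each term of $\mathcal E_\al$ contains a non-main harmonic, or has degree at least five, or contains a contraction of two $z$-derivatives. In the last case one of the two falls on a pulse or is the outer derivative. These terms gain $\la^{-1/4}$, $\la^{0.12}\mathfrak s^2$ and $\la^{-0.9}$ respectively. So $[\mathcal E_\al]_\al\le\la^{-0.04}$.
\end{itemize}

The rest of the difference between \eqref{e:pulse} and \eqref{e:model} is
\begin{align*}
&i(2\ep^5S_\al'-q_\al)\p_xb_\al+\ep\p_x^2b_\al+i\ep^9S_\al''b_\al+\sum_p\si_{\al p}(|b_p|^2-f_p^2)b_\al\\
&\qquad+(2i\ep^9S_\al'+2\ep^5\p_x+\ep^9\p_s)\p_sb_\al+(1-\chi)\mathcal C_\al(b).
\end{align*}
The first line is $\lp\ep$, by the bounds following \eqref{e:eik} and by \eqref{e:pot}. The operator acting on $\p_sb_\al$ costs $\lp\ep^3$. The factor $1-\chi$ is supported in the window, on a set of length $O(\ep)$. Hence this expression is bounded and Lipschitz in $[\cdot]_\al$ with constant $\lp\ep$. Finally, the derivative of $\chi\mathcal C$ at $U$ differs from its derivative at $b^0$ by $\lp\ep^{2/3}$, and $U^0$ solves the model up to $\lp\ep^{3/4}$. This proves \eqref{e:contr}.

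Set $U^1=U^0-\mathcal S\mathcal N(U^0)$ and $U^{l+1}=U^l-\mathcal S(\mathcal N(U^l)-\mathcal N(U^{l-1}))$. Then $\|U^{l+1}-U^l\|\lp2^{-l}\ep^{3/4}$. Apart from the part left over at the entrance, the residual of $U^N$ consists of $\mathcal N(U^N)-\mathcal N(U^{N-1})$, the cutoff errors, and the harmonics with $|\nu|>N$. The last are negligible because of the weight $2^{|\nu|}$. So $U^N$ satisfies (1) and (3), and the estimates above give (2).
\end{proof}

Next we remove the cutoff $\zeta$ and continue the controls into the past.

\begin{lemma}\label{l:past}
The function of Lemma~\ref{l:iter} can be modified on $\hat t\le-P/2$ and extended to $\hat t\ge-\ga$, so that it is supported in the control tubes there and satisfies, for all $l$,
\[
|\n^lu|\le C_lM^{l-2}\la^{-1/2},\qquad|\n^l\Res(u)|\le C_le^{-cN}.
\]
\end{lemma}

\begin{proof}
No pulse is present in this region. Write $u=M^{-2}e^{-iVz-iV^2t}\mathsf b(\hat t,s,y')$ with $y'=My\in\T^2$. Then \eqref{e:graph} becomes
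\[
\big(i\p_{\hat t}+\ep^9\p_s^2+M^2\ga^{-1}\Delta_{y'}\big)\mathsf b+\mathcal G(\mathsf b)=0 .
\]
Here $\mathcal G$ is at least cubic and contains at most two derivatives of each factor. Its coefficients are bounded uniformly in $M$. Use the norm
\[
\sup_{\hat t}\sum_{\kappa\in\Z^2}e^{r|\kappa|}\sup_s\sum_b\frac{r^b}{(b!)^4}|\p_s^b\mathsf b_\kappa|,\qquad r\asymp\ep^6P^{-2C_0},
\]
where $\mathsf b_\kappa$ are the Fourier coefficients in $y'$. Let $\mathsf b^0$ be the function of Lemma~\ref{l:iter}, continued for $\hat t\le-P$ by the truncated free waves $b_p^0$. Its norm is at most $\ep^{-C}\la^{-1}$. By \eqref{e:kernel}, its residual is $(1-\zeta)\mathcal G(\mathsf b^0)$ up to $O(e^{-cN})$. On the ball of radius $\la^{-0.9}$, and with the usual loss of radius, $\mathcal G$ has Lipschitz constant at most $\ep^{-C}\la^{-1.8}$.

Iterate $N$ times as in Lemma~\ref{l:iter}, now with Duhamel's formula backward from $\hat t=-P/2$. The flow in $y'$ multiplies each Fourier coefficient by a phase. It affects neither the norm nor the support in $s$, so the Duhamel operator has norm at most $\ep^{-C}$. Since $\Omega$ is nonincreasing and $|\hat t|\le C\Omega$, the estimate \eqref{e:kernel} lets us enlarge the support by only $\ep^2\Omega/(2N)$ in each step. The corrections have total norm at most $\la^{-2}$, and the final residual has norm $O(e^{-cN})$. As $M\le e^{Cj}$, the stated bounds follow.
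\end{proof}

\subsection{Joining the stages}

\begin{lemma}\label{l:join}
The hypothesis of Lemma~\ref{l:iter} holds at every stage.
\end{lemma}

\begin{proof}
It is vacuous for $j=j_0$. Suppose it holds up to stage $j$, and let $h=b-b^0$. By Lemma~\ref{l:iter}(2) and (3), in each stage $j'\le j$ the function $h$ solves the linearized model with a right hand side $\lp\ep_{j'}$.

The change of lines at an entrance causes an error of the same size. Indeed, across a pulse of index $i\le j$ the two lines differ in $s$ by at most $C\ep^4\ell_i/\ell\le1$. On the other hand, $\p_sb_\al\lp\ga_i/\ga+\ep$ there, and $\ga_i\ell_i\le\ga\ell$. For $i>j$ the lines differ by $O(\ep^4)$. The change of unit from one stage to the next only decreases $b$ and $h$.

We estimate $h$ in the norms $|\cdot|_x$. While a pulse takes part in no reaction, the variation of its intensity is transported without change. By the proof of Lemma~\ref{l:model}, its errors add up and are multiplied once by a factor $\lp1$. In particular the signal of index $j$ reaches its reaction with $h\lp\ep_jw_j$, since it has existed for $O(j^{2/3})$ stages.

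Let $\iota$ be the largest relative variation of intensity on the plateaus of the new signals of one layer, and let $\iota'$ be the same quantity for the next layer. On a plateau the linearized system has coefficients independent of $x$, so Lemma~\ref{l:amp}(2) applies to all $x$-derivatives. By \eqref{e:budget}, a pump which has been used once has a relative variation at most $2(\iota+\iota')+P^C\ep$. Hence
\[
\iota'\le\tfrac4{100}(\iota+\iota')+P^C\ep,\qquad\text{so that}\qquad\iota'\le\tfrac1{10}\iota+2P^C\ep .
\]
The ratio of the values of $P^C\ep$ in consecutive layers tends to $1$. Therefore $\iota\lp\ep$ in every layer.

Rotating the phase of a pump in \eqref{e:ode} rotates the idler and leaves the signal unchanged. So the whole error of a new signal depends only on its incoming error, the right hand sides, and the variations of the pump intensities on their plateaus. It is $\lp\ep$. After the eight reactions of the next layer, the errors of these pulses and of the idlers produced are still $\lp\ep$. They take part in no later reaction. Thus a pulse of index $i\le j$ has $h\lp\ep_i$, and $\ep_i\le\ep_j^{0.9}$ by \eqref{e:range}. By Lemma~\ref{l:model}, $\|h\|\lp\ep_j^{0.9}$ in stage $j$. This implies the hypothesis for stage $j+1$.
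\end{proof}

For $j>j_0$, multiply each newly entering pulse by a cutoff which rises from $0$ to $1$ on $-3\le s\le-2$. It meets no other tube there. The stages now fit together into a smooth function $u^\flat$ on $-\tau_{j_0}\le t<0$. We record the bounds for the terms of stage $j$.
\begin{itemize}
\item[(a)] The $l$-th derivatives of a pulse are at most $C_l\sqrt\ga\,(M|k_\al|)^{l-2}$, since $|b_\al|\le C$.
\item[(b)] The $l$-th derivatives of the controls are at most $C_lM^{l-2}\la^{-1/2}$. At each time their support has length at most $\ep^{-C}$ in $z$.
\item[(c)] The sum of the other harmonics is at most $M^{-2}\la^{-1}$. For $l\ge1$ its $l$-th derivatives are at most $C_l\la^{-1/5}(M\la^{1.01})^{l-2}$.
\item[(d)] The residual is at most $C_le^{-cN}$ in $H^l$, except where new pulses are cut off. That happens for $-\tau_{j-1}<t<-\tau_j$ and contributes at most $C_l\exp(-\frac12\Ga_{j+j^{2/3}-2})$.
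\end{itemize}
At a fixed time only finitely many pulses are present. So $u^\flat(t)\in H^\infty$ by (b).

\section{Finite Time Blow-up of SMCF}\label{s:proof}

\subsection{Correction near the singular time}

The residuals of old stages persist up to $t=0$. We remove them now. Let $I_K=[-\tau_K,-\tau_{K+1}]$.

\begin{lemma}\label{l:final}
For $K\ge j_0$ there are $\tilde u_K\in C^1(I_K;H^\infty)$, with $\tilde u_{j_0}=u^\flat$, such that for all $l$
\[
\|\tilde u_K-u^\flat\|_{C^l}\le C_l\tau_K^{1/2},\qquad
\|\Res(\tilde u_K)\|_{H^l}+\|(\tilde u_K-\tilde u_{K+1})(-\tau_{K+1})\|_{H^l}\le C_le^{-K^4\Ga_K}.
\]
Moreover $\tilde u_K=u^\flat$ unless $K^{0.8}>j_0$.
\end{lemma}

\begin{proof}
Let $i=\lceil K^{0.8}\rceil$. We have $\Ga_{K+K^{2/3}-2}\ge e^{K^{1/6}/3}\Ga_K$ and $N_{i-2}\ge e^{K^{0.53}}$. By (d), the stages of index at least $i-1$ already satisfy the required bound on $I_K$. If $i\le j_0$, take $\tilde u_K=u^\flat$.

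Otherwise consider the gap between the windows of stages $i$ and $i+1$ at $t=0$. By \eqref{e:gap} it has length at least $ci^{-0.1}V_i\tau_i$. The pulses in it are at rest and occupy a fraction $o(1)$ of it. During $[-\tau_K,0]$ its ends move by $O(V_i\tau_K)$. So there is a point $z_i$ near which $u^\flat$ vanishes throughout this time. Only stages of index at most $i+1$ occur to its left, and only stages of index at least $i$ occur to its right.

The left part $u^{(0)}$ of $u^\flat$ has compact support and is smooth up to $t=0$. Define
\[
u^{(l+1)}(t)=u^{(0)}(0)+\sqrt{-1}\int_0^t\dv\mathsf f'(\n u^{(l)})\,dt' .
\]
This iteration does not enlarge supports in $z$. Use the norm $\sup\sum_\be r^{|\be|}|\p^\be u|/(|\be|!)^4$ in $(y,z)$, with $r=e^{-Ci}$. In this norm $\n u^{(0)}$ is small and $\Res(u^{(0)})$ is at most $1$. Reduce $r$ by the factor $1-1/N_K$ in each step. Each of the first $N_K$ steps then contracts by the factor $\tau_Ke^{Ci}N_K^C\le\tau_K^{3/4}$.

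Let $\tilde u_K=u^{(N_K)}$ to the left of $z_i$, and $\tilde u_K=u^\flat$ to the right. In the above norm, the correction is at most $2\tau_K$ and the residual on the left is $O(2^{-N_K})$. The iteration is local and does not depend on $K$. Hence $\tilde u_K-\tilde u_{K+1}$ is $O(2^{-N_K})$ to the left of $z_i$. If $i$ increases from $K$ to $K+1$, the difference on $[z_i,z_{i+1}]$ is bounded by the residual of $u^\flat$ there, which is $O(e^{-cN_{i-2}})$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{The solution.} On $I_K$ all pulses belong to stages of index at most $K+1$. Put $\Lambda=Me^K$. By (a)--(c) and Lemma~\ref{l:final}, the slope of $\tilde u_K$ is small and $|\n^{2+l}\tilde u_K|\le C_l\sqrt{\ga_K}\Lambda^l$. After rescaling by $\Lambda$, Lemma~\ref{l:stab}(2) applies with $a=\sqrt{\ga_K}/\Lambda$. The rescaled interval $I$ satisfies $a^2|I|\le\ga_K\tau_K=K\Ga_K$. The rescaling changes the $H^k$ norms by factors at most $e^{C_kK}$.

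For a large $K'$, solve \eqref{e:graph} backward from the data $\tilde u_{K'}(-\tau_{K'+1})$. Let $E_K=\sup_{I_K}\|u-\tilde u_K\|_{H^k}$ and $E_{K'+1}=0$. As long as the $C^3$ hypothesis of Lemma~\ref{l:stab} holds, we have
\[
E_K\le e^{C_kK\Ga_K}\big(E_{K+1}+e^{-K^4\Ga_K}\big).
\]
Therefore
\begin{equation}\label{e:close}
E_K\le\sum_{l\ge K}\exp\big((C_kl^2-l^4)\Ga_l\big)\le C_k'e^{-\Ga_K}.
\end{equation}
For $k=5$ and large $j_0$, this is stronger than the $C^3$ hypothesis. By continuity and Lemma~\ref{l:stab}(1), the solution exists down to $-\tau_{j_0}$ and satisfies \eqref{e:close} for every $k$. The bounds do not depend on $K'$. As $K'\to\infty$, a subsequence converges locally smoothly to an $H^\infty$ solution $u$ on $[-\tau_{j_0},0)$ which satisfies \eqref{e:close}.

\emph{Its behavior.} On $I_K$ we have $|\n^2u|\le C\sqrt{\ga_K}$. At each such time, the most recently amplified signal has $|b_\al|\ge c$ at its center. No other pulse there has the same frequency. By (b) and (c), the Fourier coefficient of $\Delta u$ in $y$ at $Mk_\al$ has modulus at least $c\sqrt{\ga_K}$ there. Since the slope is small, $\sup|\H|$ and $\sup|\A|$ are both comparable to $\sqrt{\ga_K}$. As $|t|\asymp\tau_K$ and $\ga_K\tau_K=K\Ga_K=\tau_K^{-o(1)}$, this proves (1).

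By (a) and \eqref{e:range}, a pulse of stage $j$ has $C^{1,\al}$ norm at most $C\sqrt{\ga_j}\,\la_j^{-0.95(1-\al)}$. These bounds are summable over all pulses. The remaining terms are bounded in $C^2$. So $u(t)$ is bounded in $C^{1,\al}$. The pulses and harmonics of stage $j$ lie in $|z|\le CV_j\tau_j$, which tends to $0$. The controls and the corrections are bounded in every $C^l$. This proves (3).

\emph{Smallness.} Replace $u$ by $Mu(t/M^2,y/M,z/M)$, which is a solution on $\T^2\times\R$ with lifespan $T=M^2\tau_{j_0}$. By (a)--(c), Lemma~\ref{l:final} and \eqref{e:close}, its $C^1$ norm tends to $0$ as $j_0\to\infty$, uniformly in time. This completes (2).

Suppose that a function has support of length $L$ in $z$ and satisfies $|\n^lu|\le BM^{l-2}$ for $l\le m$. After the rescaling its $H^m$ norm is at most $CB(L/M)^{1/2}$. At the initial time, $u^\flat$ consists of the disjoint pulses of stage $j_0$ and of the controls of all stages. Hence, by (a), (b) and \eqref{e:close},
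\[
\|u_0\|_{H^m}\le CM^{-1/2}\Big(\la_{j_0}^m+\sum_{j\ge j_0}\ep_j^{-C}\la_j^{-1/2}\Big)+CM^Ce^{-\Ga_{j_0}}\le C\la_{j_0}^{-1}.
\]
This is less than $\delta$ when $j_0$ is large.
\end{proof}

\end{document}
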